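\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ff}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\by}{\mathbf y}
\newcommand{\RS}{\mathrm{RS}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Locally testable codes with hierarchical locality\\ from covering maps of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Algebraic codes with hierarchical locality (H-LRC codes) and availability are built from fibers of covering maps, and they owe their distance to a global degree condition. We construct H-LRC codes with availability, of unbounded length over a fixed field, that are defined by their repair groups alone. Every symbol lies in eight Reed-Solomon codes of bounded length and arbitrarily small rate, and the rate and distance are essentially those of the product of these eight codes. The codes are locally testable with a constant number of queries. Degrees add under coordinatewise multiplication, so we obtain asymptotically good locally testable codes with the multiplication property. The rate estimate comes from an interpolation theorem for Lang coverings of affine space, whose degree bound does not depend on the degree of the covering. As an application, we show that satisfiability of a 3-CNF formula with $s$ clauses has probabilistically checkable proofs of length $O(s\log s)$ with $O(1)$ queries.
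\end{abstract}

\section{Introduction}
In a locally recoverable (LRC) code, an erased symbol can be rebuilt from a small repair group \cite{GHSY}. Hierarchical locality asks for nested groups \cite{SAK}, and availability asks for several disjoint groups for each symbol \cite{RPDV}. Algebraic constructions realize the groups as fibers of covering maps \cite{TB,BTV,HMM}, and Ballentine, Barg, and Vl\u adu\c t \cite{BBV} use fiber products of curves to obtain both properties at once. In their codes the repair groups close up into blocks of bounded size. The distance of a long code therefore comes from a global condition, which no small set of symbols can witness.

In this paper we construct algebraic H-LRC codes with availability in which the repair groups do all the work. A word is a codeword exactly when it has degree at most $D$ on each repair group, a copy of $\ff_q$ with $q$ fixed. Our main result, Theorem~\ref{thm:main}, shows that for $D\approx\eta q$ and $0<\eta\le1/4$ these codes have rate about $\eta^8$ or more and relative distance about $(1-\eta)^8$ or more, whatever their length. Moreover, reading one random repair group tests whether a word is close to the code. As for Reed-Solomon (RS) codes, the product of codewords of degrees $D$ and $D'$ has degree $D+D'$.

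Asymptotically good locally testable codes were found by Dinur, Evra, Livne, Lubotzky, and Mozes \cite{DELLM} and by Panteleev and Kalachev \cite{PK}. Their rate estimates, like those for Tanner and expander codes \cite{Tanner,SS}, count constraints and so need local codes of high rate. Multiplication needs local codes of low rate, for which this count is negative. Dinur, Liu, and Zhang \cite{DLZ} built locally testable codes with the multiplication property on high-dimensional expanders, and left open whether the rate stays bounded away from zero in that range. Kopparty and Tamo \cite{KT} obtained positive rate for Tanner codes with RS constraints of any rate, on graphs whose degree grows as a power of the length. Locality from higher-dimensional varieties has also been studied, for elliptic surfaces in \cite{BF} and for asymptotically good codes on Siegel modular varieties in \cite{Maeda}. To our knowledge, no asymptotically good locally testable codes with the multiplication property were known.

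One reason for seeking such codes is the construction of short probabilistically checkable proofs (PCPs). For instances of size $s$, the known length with constantly many queries is $s(\log s)^{O(1)}$ \cite{BS,Dinur}, while algebraic geometric codes give length $O(s)$ with $s^{\varepsilon}$ queries and a nonuniform verifier \cite{BKKMS}. Theorem~\ref{thm:pcp} gives length $O(s\log s)$ with constantly many queries.

The new ingredient is the interpolation theorem of Section~\ref{sec:cover}. Its coverings resemble the varieties of Deligne and Lusztig \cite{DL}, which were used for codes by Hansen \cite{Hansen}. Its proof combines a perturbation estimate in the spirit of Fontaine \cite{Fontaine} with the familiar use of the Cartier operator to produce global sections; see, e.g., \cite{Schwede}. The groups and the spectral estimate of Section~\ref{sec:groups} follow \cite{KO,EJ}, and the argument for testability in Section~\ref{sec:test} is adapted from \cite{DELLM}.

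\section{Definitions}
Write $\ff=\ff_q$. A code is a linear space of functions $\Omega\to\ff$ on a finite set, and $\dist$ denotes relative Hamming distance. We use the following strict form of the definition in \cite{BBV}.

\begin{definition}[H-LRC codes with availability]
A code has locality $(r,\rho)$ and availability $\tau$ if every coordinate $\omega$ lies in $\tau$ sets, any two meeting only in $\omega$, on each of which the code has dimension at most $r$ and distance at least $\rho$. It is H-LRC with parameters $((r_1,\rho_1),(r_2,\rho_2))$ and availability $(\tau_1,\tau_2)$ if it has locality $(r_1,\rho_1)$ and availability $\tau_1$, and each of the corresponding restrictions, called middle codes, has locality $(r_2,\rho_2)$ and availability $\tau_2$.
\end{definition}

\begin{definition}[Local testability]
A code $\cC$ is locally testable with $Q$ queries and soundness $\kappa$ if some randomized test reads $Q$ symbols of a word $f$, always accepts codewords, and rejects with probability at least $\kappa\dist(f,\cC)$.
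\end{definition}

Let $\cC*\cC'$ be the span of the coordinatewise products of words of $\cC$ and $\cC'$. For $0\le D<q$, let $\RS_D^k$ be the space of functions on $\ff^k$ given by polynomials of degree at most $D$ in each variable. Its relative distance is $(1-D/q)^k$. For a vector $a$, we write $a^{[r]}$ for the vector of $r$th powers of its coordinates.

\section{LRC codes from coverings of affine space}\label{sec:cover}
Let $\ell$ be a prime power, let $q=\ell^h$, and put $r_i=\ell^{i-1}$ for $i=1,\dots,h$. Let $V=\ff^N$, a space of row vectors. For each $i$ choose $N\times N$ matrices $e_{i,1},\dots,e_{i,k_i}$ over $\ff$ with $e_{i,c}e_{i,c'}=0$ for all $c,c'$. Nothing is assumed about matrices with different $i$. Put
\[
E_i(a)=I+\sum_{c=1}^{k_i}a_c^{r_i}e_{i,c},
\]
so that $E_i(a+b)=E_i(a)E_i(b)$ over any commutative $\ff$-algebra.

Let $d=\sum_i k_i$, and split $y=(y_1,\dots,y_d)$ into blocks $\by_1,\dots,\by_h$ of sizes $k_1,\dots,k_h$. The additive group $\ff^{k_i}$ acts on $\ff^d\times V$ by
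\[
(y,v)\circ_i a=(y+a,\;vE_i(a)),
\]
where $a$ is added to the $i$th block. We call the orbits \emph{$i$-cells}. For a set $\Omega$ stable under all $h$ actions, define
\[
\cC(\Omega,D)=\{f:\Omega\to\ff\mid (a\mapsto f(\omega\circ_i a))\in\RS_D^{k_i}\text{ for all }\omega,i\}.
\]
Put
\begin{equation}\label{eq:B}
B_0=d\Big(1+\frac{2q}{\ell-1}\Big),\qquad B=\lfloor B_0\rfloor+1.
\end{equation}
These numbers do not depend on $N$.

\begin{theorem}\label{thm:interp}
Let $B\le D<q$, and let $A\subset\ff$ have size $D-B+1$. Every function on $\{(y,v)\in\Omega: y\in A^d\}$ extends to a codeword of $\cC(\Omega,D)$.
\end{theorem}
The proof takes up the rest of this section.

\subsection{The covering and its degree function}
Let $P=\ff[y_1,\dots,y_d]$, and define
\[
u(y)=E_1(\by_1^{[q]}-\by_1)\cdots E_h(\by_h^{[q]}-\by_h),\qquad
\cO=P[v_1,\dots,v_N]\big/\big(v^{[q]}-v\,u(y)\big).
\]
The ring $\cO$ is a free $P$-module, with basis the monomials in $v$ whose exponents are less than $q$. The Jacobian of the equations with respect to $v$ is $-u$, which is invertible. Thus $\cO$ is \'etale over $P$, and hence reduced. For $y\in\ff^d$ we have $u(y)=I$. So the $\ff$-points of the covering form the set $\ff^d\times V$, and $\cO/(y_1,\dots,y_d)$ is the ring of all functions $V\to\ff$.

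Give $P$ the absolute value $|f|=2^{\deg f}$, where $\deg$ is total degree, and extend it to a complete algebraically closed field $\KK\supset P$. For $\varphi\in\cO$ put
\[
\deg\varphi=\max_\sigma\log_2|\sigma(\varphi)|,
\]
the maximum being over the $P$-algebra homomorphisms $\sigma:\cO\to\KK$. Clearly $\deg(\varphi+\psi)\le\max(\deg\varphi,\deg\psi)$ and $\deg(\varphi\psi)\le\deg\varphi+\deg\psi$.

\begin{lemma}\label{lem:deg}
Suppose that $\deg\varphi\le D$, where $D\ge0$.
\begin{enumerate}
\item[(a)] $\varphi$ is a root of a polynomial $X^n+c_1X^{n-1}+\dots+c_n$ with $c_j\in P$ and $\deg c_j\le jD$.
\item[(b)] For all $\omega\in\ff^d\times V$ and all $i$, the function $a\mapsto\varphi(\omega\circ_i a)$ is a polynomial of total degree at most $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take the characteristic polynomial of multiplication by $\varphi$. Its roots in $\KK$ are the elements $\sigma(\varphi)$.

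For (b), let $\omega=(y,v)$ and treat $a$ as a vector of indeterminates. We have $u(y+a)=E_i(a^{[q]}-a)$ and $(vE_i(a))^{[q]}=vE_i(a^{[q]})$. Hence $(y+a,vE_i(a))$ defines a homomorphism $\cO\to\ff[a]$. The image of $\varphi$ satisfies a monic equation whose $j$th coefficient has degree at most $jD$, so it has degree at most $D$.
\end{proof}

Next we show that every branch $\sigma$ of the covering continues to a polydisc whose radius is independent of $N$. Put $\tau=2^{q/(\ell-1)}$ and fix $0<\rho<\tau^{-2}$. Let $\cT$ be the ring of series $\sum_\beta p_\beta\delta^\beta$ over $\KK$, in variables $\delta_1,\dots,\delta_d$, such that $|p_\beta|\rho^{|\beta|}\to0$. It is complete for the Gauss norm $\max_\beta|p_\beta|\rho^{|\beta|}$, which is multiplicative. The norm of a vector or matrix is the largest norm of an entry.

\begin{lemma}\label{lem:taylor}
For every $\sigma$ there is an $\ff$-algebra homomorphism $T:\cO\to\cT$ with $T(y)=y+\delta$, such that $T\varphi$ has constant term $\sigma(\varphi)$ and $\|T\varphi\|\le2^{\deg\varphi}$ for all $\varphi$.
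\end{lemma}
\begin{proof}
Write $u_0=u(y)$ and $u_\delta=u(y+\delta)$. Let $U_i$ be the product of the first $i-1$ factors of $u_0$. The $j$th factor of $u_0$ or $u_\delta$ has norm at most $2^{qr_j}$, and so does its inverse. Since $r_1+\dots+r_{i-1}=(r_i-1)/(\ell-1)$ and $r_1+\dots+r_h=(q-1)/(\ell-1)$,
\[
\|U_i^{\pm1}\|\le\tau^{r_i-1},\qquad \|u_0^{\pm1}\|,\ \|u_\delta^{\pm1}\|\le\tau^{q-1}.
\]
The vector $w_0=\sigma(v)$ satisfies $w_0^{[q]}=w_0u_0$, and therefore $\|w_0\|\le\tau$.

Let $\xi_i$ be the $i$th block of $\delta^{[q]}-\delta$, so $\|\xi_i\|\le\rho$. By the additivity of the $E_i$,
\[
u_\delta u_0^{-1}=\prod_{i=1}^hU_iE_i(\xi_i)U_i^{-1}.
\]
The $i$th factor and its inverse differ from $I$ by at most $\rho^{r_i}\tau^{2r_i-2}=\tau^{-2}(\rho\tau^2)^{r_i}<\tau^{-2}$. Consequently $\|u_0u_\delta^{-1}-I\|<\tau^{-2}$.

Define $w_{n+1}=w_n^{[q]}u_\delta^{-1}$. Then $w_1-w_0=w_0(u_0u_\delta^{-1}-I)$, so
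\[
\tau\|w_1-w_0\|<1,\qquad \tau\|w_{n+1}-w_n\|\le(\tau\|w_n-w_{n-1}\|)^q.
\]
The sequence converges to a vector $w$ with $w^{[q]}=wu_\delta$. Every $w_n$ has constant term $w_0$, and so does $w$. Define $T$ by $y\mapsto y+\delta$ and $v\mapsto w$.

Finally, let $\varphi\ne0$ and apply $T$ to its characteristic polynomial. The coefficients satisfy $\|c_j(y+\delta)\|\le2^{j\deg\varphi}$. Since the norm is multiplicative, the root $T\varphi$ has norm at most $2^{\deg\varphi}$.
\end{proof}

\subsection{Lowering the degree}
\begin{lemma}\label{lem:cartier}
Every $\varphi\in\cO$ has a unique expression $\varphi=\sum_\alpha y^\alpha\varphi_\alpha^q$, where $\alpha\in\{0,\dots,q-1\}^d$ and $\varphi_\alpha\in\cO$. The operator $\Lambda\varphi=\varphi_0$ satisfies
\begin{equation}\label{eq:contract}
\deg\Lambda\varphi-B_0\le\frac{\deg\varphi-B_0}{q}.
\end{equation}
\end{lemma}
\begin{proof}
Since $v=v^{[q]}u^{-1}$, the $q$th powers generate $\cO$ as a $P$-module. Also $P=\bigoplus_\alpha y^\alpha P^q$. This proves existence.

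Fix $\sigma$, and let $T$ be as in Lemma~\ref{lem:taylor}. Modulo $(\delta_1^q,\dots,\delta_d^q)$, the series $T\varphi$ equals the polynomial
\[
p(\delta)=\sum_\alpha(y+\delta)^\alpha\sigma(\varphi_\alpha)^q.
\]
Thus $p$ is the part of $T\varphi$ in which all exponents are less than $q$, and $\sigma(\varphi_\alpha)^q$ is the coefficient of $Z^\alpha$ in $p(Z-y)$. This determines $\sigma(\varphi_\alpha)$ for every $\sigma$. Uniqueness follows because $\cO$ is reduced and free over $P$.

The coefficient of $\delta^\beta$ in $p$ has absolute value at most $2^{\deg\varphi}\rho^{-|\beta|}$, and $|\beta|\le d(q-1)$. As $|y_c|=2$, we obtain
\[
|\sigma(\varphi_0)|^q\le2^{\deg\varphi}(2/\rho)^{d(q-1)}.
\]
Letting $\rho\to\tau^{-2}$ gives $q\deg\varphi_0\le\deg\varphi+(q-1)B_0$.
\end{proof}

For $J\subset\{1,\dots,d\}$ let $\cO_J=\cO/(y_c:c\in J)$. This is the ring of the same construction with the matrices indexed by $J$ left out, so it has its own degree function and its own operator $\Lambda$. By uniqueness in Lemma~\ref{lem:cartier}, $\Lambda$ commutes with the reduction $\cO\to\cO_J$, and $\Lambda(\varphi^q)=\varphi$.

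\begin{proposition}\label{prop:extend}
Let $D\ge0$. Every $\varphi\in\cO_J$ of degree at most $D$ is the reduction of an element of $\cO$ of degree at most $D+B$.
\end{proposition}
\begin{proof}
Repeated use of the equation in Lemma~\ref{lem:deg}(a) gives, for each $t\ge1$,
\[
\varphi^{q^t}=\sum_{j<n}b_j\varphi^j,\qquad b_j\in\ff[y_c:c\notin J],\quad \deg b_j\le q^tD.
\]
Fix any lift $\psi\in\cO$ of $\varphi$. Then $\Psi=\sum_j b_j\psi^j$ lifts $\varphi^{q^t}$, and $\deg\Psi\le q^tD+C$ with $C$ independent of $t$. The element $\Lambda^t\Psi$ lifts $\varphi$. By \eqref{eq:contract} its degree is at most $D+B_0+Cq^{-t}$, which is less than $D+B$ for large $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interp}]
Apply Proposition~\ref{prop:extend} with $J=\{1,\dots,d\}$ and $D=0$. It shows that every function on the fiber $y=0$ is the restriction of an element of $\cO$ of degree at most $B$. Translations of $y$ by $\ff^d$ preserve $u$ and the degree, so the same holds for every fiber over $\ff^d$.

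For each $z\in A^d$, choose such an element $\varphi_z$ with the prescribed values on the fiber over $z$. Let $L_z(y)$ be the Lagrange polynomial of $z$ on the grid $A^d$. It has degree at most $D-B$ in each variable. By Lemma~\ref{lem:deg}(b), the function $\sum_zL_z\varphi_z$ belongs to $\cC(\Omega,D)$, and it takes the prescribed values.
\end{proof}

\begin{remark}\label{rem:alg}
For fixed $q$ and $d$, an element of degree at most $B$ with given values on the fiber $y=0$ can be computed in time $2^{O(N)}$. Start from the interpolating polynomial in $v$. It has total degree less than $qN$ in $v$, hence degree $O(N)$ in $\cO$. Apply $\Lambda$, which preserves the values on the fiber, $O(\log N)$ times.

To apply $\Lambda$ to a polynomial in $(y,v)$, substitute $v^{[q]}u^{-1}$ for $v$, keep the monomials whose exponents are all divisible by $q$, and divide the exponents by $q$. The degree in $v$ does not grow and the degree in $y$ stays $O(N)$, so only $2^{O(N)}$ monomials occur.
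\end{remark}

\begin{example}
Let $q=\ell^2$, and let the two actions on triples $(y_1,y_2,w)$ be
\[
(y_1,y_2,w)\mapsto(y_1+a,\,y_2,\,w),\qquad (y_1,y_2,w)\mapsto(y_1,\,y_2+a,\,w+a^\ell y_1).
\]
They arise from two $3\times3$ matrices acting on $v=(1,y_1,w)$. The function $w-y_1y_2^\ell$ is linear on the 1-cells and constant on the 2-cells. The function $w^\ell$ is constant on the 1-cells and linear on the 2-cells, because $a^q=a$. Thus the products $(w-y_1y_2^\ell)^j(w^\ell)^{j'}$ with $j,j'<\ell$ have degree less than $\sqrt q$ on every cell. On the fiber $y=0$ they give all $q$ monomials in $w$. Theorem~\ref{thm:interp} says that degree $O(\sqrt q)$ still suffices for two actions on a fiber of any dimension.
\end{example}

\section{H-LRC codes with availability from matrix groups}\label{sec:groups}
From now on $\ell\ge32$, $h=4$, $q=\ell^4$, and $k_i=2$ for all $i$. Thus $d=8$, and \eqref{eq:B} gives $B\le17q/\ell$.

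Let $R=\ff[t]/(t^m)$ with $m\ge2$, and let $\epsilon_{ij}$ denote the $4\times4$ matrix units. For $a\in\ff^2$ put
\[
H(a)=I+a_1\epsilon_{12}+a_2\epsilon_{34},\qquad H'(a)=I+a_1\epsilon_{23}+a_2t\epsilon_{41}.
\]
Let $\Gamma=\Gamma_m\subset GL_4(R)$ be generated by the two groups $H$ and $H'$. Its elements are upper unitriangular modulo $t$, so
\[
\theta(g)=\big((g_{12},g_{34}),\,(g_{23},g_{41}/t)\big)\bmod t
\]
is a homomorphism onto $\ff^2\times\ff^2$.

For distinct $i,j,k$, the commutator of $I+a\epsilon_{ij}$ and $I+b\epsilon_{jk}$ is $I+ab\epsilon_{ik}$. Hence $\Gamma$ contains $I+t\epsilon_{42}$. If it contains $I+c\epsilon_{12}$, then it also contains $I+c\epsilon_{13}$, $I+c\epsilon_{14}$, and $I+ct\epsilon_{12}$. Together with reduction modulo $t^m$, this shows that
\begin{equation}\label{eq:size}
|\Gamma_m|\ge q^m,\qquad |\Gamma_m|\le|\Gamma_{m+1}|\le q^{16}|\Gamma_m|.
\end{equation}

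Let $V$ be the space of $4\times4$ matrices over $R$, so $N=16m$. Let $E_1(a),\dots,E_4(a)$ be the $\ff$-linear maps that send $g\in V$ to
\[
H(a^{[r_1]})\,g,\qquad H'(a^{[r_2]})\,g,\qquad g\,H(a^{[r_3]}),\qquad g\,H'(a^{[r_4]}).
\]
They have the form required in Section~\ref{sec:cover}. The set
\[
\Omega=\big\{(y,g)\in\ff^8\times\Gamma:\ \theta(g)=(\by_1^{[r_1]}+\by_3^{[r_3]},\ \by_2^{[r_2]}+\by_4^{[r_4]})\big\}
\]
is stable under the four actions. It has $q^4|\Gamma|$ points, equally distributed over the values of $y$. We write $\cC_D=\cC(\Omega,D)$.

The left actions $1,2$ commute with the right actions $3,4$. The orbits generated by the left actions are the $q^4$ level sets of $(\by_3,\by_4)$. The map $(y,g)\mapsto g$ identifies each of them with $\Gamma$, and its cells with the cosets of $H$ and $H'$. The same holds on the right, with $(\by_1,\by_2)$ in place of $(\by_3,\by_4)$.

Give real functions on $\Omega$ the inner product $\langle f,f'\rangle=\EE ff'$. Let $\Pi_i$ average over the $i$-cells, and let $\Pi_L$ and $\Pi_R$ average over the left and right orbits. Then $\Pi_L\Pi_R=\EE$.

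\begin{lemma}\label{lem:exp}
With $\lambda=8/\sqrt q$, we have $\|\Pi_1\Pi_2-\Pi_L\|\le\lambda$ and $\|\Pi_3\Pi_4-\Pi_R\|\le\lambda$.
\end{lemma}
\begin{proof}
It suffices to work in the regular representation of $\Gamma$. Put $\varepsilon=q^{-1/2}$. Let $p_1,\dots,p_4$ average over the subgroups $I+\ff\epsilon_{12}$, $I+\ff\epsilon_{23}$, $I+\ff\epsilon_{34}$, $I+\ff t\epsilon_{41}$. Cyclically opposite subgroups commute, and the averages over $H$ and $H'$ are $p_1p_3$ and $p_2p_4$.

Consider two cyclically adjacent subgroups $\{k(a)\}$ and $\{k'(b)\}$, with projections $p$ and $p'$. They satisfy $k(a)k'(b)=z(ab)k'(b)k(a)$, where $z$ is a one-parameter subgroup commuting with both. Let $Z$ average over $z$. On the image of $Z$, the projections $p,p'$ commute. For $b\ne0$, averaging the identity $pk'(b)p=z(ab)pk'(b)p$ over $a$ shows that $pk'(b)p$ vanishes on $\ker Z$. So on $\ker Z$ we have $pp'p=p/q$, whence $\|pp'\|\le\varepsilon$ and $\|p+p'\|\le1+\varepsilon$ there.

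Write $\bar p=1-p$. On both subspaces we obtain
\[
\|pp'-p'p\|\le2\varepsilon,\qquad (\bar p+\bar p')^2\ge(1-\varepsilon)(\bar p+\bar p').
\]
The second inequality says that $\bar p\bar p'+\bar p'\bar p\ge-\varepsilon(\bar p+\bar p')$. For opposite subgroups $\bar p\bar p'\ge0$. Therefore $\Delta=\sum_c\bar p_c$ satisfies $\Delta^2\ge(1-2\varepsilon)\Delta$. The kernel of $\Delta$ consists of the constants, so $\Delta\ge1-2\varepsilon\ge1/2$ on functions of mean zero.

Let $f$ have mean zero, and put $f'=p_1p_3p_2p_4f$. Then $\bar p_1f'=\bar p_3f'=0$, and the commutator bound gives $\|\bar p_2f'\|,\|\bar p_4f'\|\le4\varepsilon\|f\|$. Hence $\frac12\|f'\|^2\le\langle f',\Delta f'\rangle\le32\varepsilon^2\|f\|^2$.
\end{proof}

\begin{proposition}\label{prop:param}
Let $0\le D\le q-2$.
\begin{enumerate}
\item[(a)] $\cC_D$ is H-LRC with parameters $\big(((D+1)^2,(q-D)^2),(D+1,q-D)\big)$ and availability $(4,2)$.
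\item[(b)] If $D\ge B$, its rate is at least $((D-B+1)/q)^8$.
\item[(c)] Its relative distance is at least $(1-D/q)^8-2\lambda$.
\item[(d)] On a single right orbit, the code defined by the constraints on the 3-cells and 4-cells has relative distance at least $(1-D/q)^4-\lambda$.
\end{enumerate}
\end{proposition}
\begin{proof}
The four cells through a point vary different blocks of $y$, so they meet only in that point. Each carries a subcode of $\RS_D^2$, whose rows and columns are the small repair groups. This proves (a). Part (b) follows from Theorem~\ref{thm:interp}.

For (c), let $s$ be the indicator function of the support of a nonzero codeword, and put $\delta_0=(1-D/q)^2$. Then $\Pi_is\ge\delta_0s$ pointwise for each $i$. By Lemma~\ref{lem:exp},
\[
\delta_0^4\,\EE s\le\langle s,\Pi_1\Pi_2\Pi_3\Pi_4s\rangle\le(\EE s)^2+2\lambda\,\EE s.
\]
The same argument with $\Pi_3\Pi_4$ on one orbit proves (d).
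\end{proof}

\section{Local testability}\label{sec:test}
A \emph{line} is a row or a column of a cell. Each point lies on eight lines, and $f\in\cC_D$ if and only if $f$ has degree at most $D$ on every line. The \emph{line test} reads a uniformly random line and checks this condition. Throughout this section $D\le q/4$, so $\delta_0=(1-D/q)^2>1/2$.

We use the bivariate testing theorem of Polishchuk and Spielman \cite{PS} (see \cite{BCIKS} for a corrected proof of its main lemma), in the following form. Let $f,f'$ be functions from $\ff^2$ to a field containing $\ff$. Suppose that $f$ has degree at most $D$ in the first variable and $f'$ has degree at most $D$ in the second. If $\dist(f,f')<\eta^2$ and $q>2\eta q+2D$, then some $g$ of degree at most $D$ in each variable satisfies $\dist(f,g)<2\eta^2$.

Since $D\le q/4$, any $\eta<1/4$ is allowed. It follows that there is always such a $g$ with
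\begin{equation}\label{eq:PS}
\dist(f,g)\le16\dist(f,f').
\end{equation}

\begin{lemma}\label{lem:robust}
There are absolute constants $K_4$ and $K$ with the following properties.
\begin{enumerate}
\item[(a)] For $f:\ff^4\to\ff$, let $\varepsilon_c$ be the distance from $f$ to the functions of degree at most $D$ in the $c$th variable. Then $\dist(f,\RS_D^4)\le K_4\sum_c\varepsilon_c$.
\item[(b)] Let $f,f'$ be arrays on $\ff^2\times\ff^2$ such that the rows of $f$ and the columns of $f'$ lie in $\RS_D^2$. Then there is $g\in\RS_D^4$ such that the fraction of rows where $g\neq f$, plus the fraction of columns where $g\neq f'$, is at most $K\dist(f,f')$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (a) for $k\le4$ variables by induction, starting with $K_1=1$. Apply the case $k-1$ to each slice on which the last variable is fixed, obtaining a function $f_1$. Do the same with the next-to-last variable fixed, obtaining $f_2$. Both are within $K_{k-1}\sum_c\varepsilon_c$ of $f$.

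Regard $f_1$ and $f_2$ as functions of the last two variables with values in $\RS_D^{k-2}$, and identify this vector space with an extension field of $\ff$. They disagree on a fraction at most $(4/3)^{k-2}\dist(f_1,f_2)$ of $\ff^2$. By \eqref{eq:PS} we may take $K_k=K_{k-1}(1+32(4/3)^{k-2})$.

For (b), part (a) gives $g$ with $\dist(f,g)\le2K_4\dist(f,f')$, so $\dist(f',g)\le(2K_4+1)\dist(f,f')$. Distinct words of $\RS_D^2$ differ in more than half of their positions. Thus $K=2(4K_4+1)$ works.
\end{proof}

\begin{proposition}\label{prop:test}
Suppose that $\lambda(1+4K)\le1/4$. Then the line test for $\cC_D$ has soundness at least $\kappa_0q^{-4}$, where $\kappa_0>0$ is an absolute constant.
\end{proposition}
\begin{proof}
Write $i'$ for the other index on the same side as $i$, so that $1'=2$ and $3'=4$. Below, $i$ and $j$ are always on opposite sides. An \emph{$(i,j)$-square} is an orbit of the commuting actions $i$ and $j$. It is a copy of $\ff^2\times\ff^2$ whose rows are $i$-cells and whose columns are $j$-cells, and $\Pi_i\Pi_j=\Pi_j\Pi_i$ averages over these squares.

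A \emph{system of views} consists of four functions $w_{ij}=w_{ji}$ on $\Omega$, where $w_{ij}$ lies in $\RS_D^4$ on every $(i,j)$-square. Let $d_i$ be the indicator function of the union of the $i$-cells on which $w_{ij}\ne w_{ij'}$, and put $\Phi=\sum_{i=1}^4\EE d_i$. If $\Phi=0$, the four views coincide and form a codeword.

\emph{Local correction.} Suppose that $f$ is rejected with probability $\varepsilon$. Lemma~\ref{lem:robust}(a), applied on every square, gives views with $\dist(f,w_{ij})\le8K_4\varepsilon$. Since $\delta_0>1/2$, their value $\Phi_0$ of $\Phi$ is at most $128K_4\varepsilon$.

As long as $\Phi$ can be decreased by changing one view on one square, make such a change. Each step lowers $\Phi$ by at least $q^2/|\Omega|$ and alters at most $q^4$ values. So the process ends with views within $q^2\Phi_0$ of the initial ones. We claim that at this point
\begin{equation}\label{eq:gap}
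\Phi=0\qquad\text{or}\qquad\Phi\ge\big(4(1+4K)q^2\big)^{-2}.
\end{equation}
If $\Phi_0$ is below this threshold, then \eqref{eq:gap} gives $\dist(f,\cC_D)=O(q^2\varepsilon)$. Otherwise $\varepsilon$ is at least an absolute constant times $q^{-4}$. In both cases the proposition follows.

\emph{Proof of \eqref{eq:gap}.} On an $(i,j)$-square, the rows of $w_{ij'}$ and the columns of $w_{i'j}$ lie in $\RS_D^2$. Wherever these two functions differ, one of them differs from $w_{i'j'}$, so $d_{i'}+d_{j'}\ge1$ there. Replacing $w_{ij}$ on the square by the array of Lemma~\ref{lem:robust}(b) cannot decrease $\Phi$. Therefore
\begin{equation}\label{eq:min}
\Pi_i\Pi_j(d_i+d_j)\le K\,\Pi_i\Pi_j(d_{i'}+d_{j'})
\end{equation}
pointwise.

On an $i$-cell where $d_i=1$, the views $w_{ij}$ and $w_{ij'}$ differ on at least half of the points. At each such point, two consecutive terms of $w_{ij},w_{i'j},w_{i'j'},w_{ij'}$ differ. Hence
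\[
\tfrac12d_i\le\Pi_i(d_{i'}+d_j+d_{j'}).
\]
Now use $d_k=\Pi_kd_k$ for every $k$, and apply \eqref{eq:min} to the last two terms. We obtain
\[
\tfrac12d_i\le\Pi_i\Pi_{i'}d_{i'}
+K\big(\Pi_j\Pi_i\Pi_{i'}d_{i'}+\Pi_i\Pi_j\Pi_{j'}d_{j'}\big)
+K\big(\Pi_{j'}\Pi_i\Pi_{i'}d_{i'}+\Pi_i\Pi_{j'}\Pi_jd_j\big).
\]
Let $M=\max_k\|d_k\|$. A left or right orbit has density $q^{-4}$, so $\|\Pi_Ld_k\|$ and $\|\Pi_Rd_k\|$ are at most $q^2\|d_k\|^2$. By Lemma~\ref{lem:exp}, each of the five products of operators above yields a function of norm at most $\lambda M+q^2M^2$. Choosing $i$ with $\|d_i\|=M$ gives
\[
\tfrac12M\le(1+4K)(\lambda M+q^2M^2).
\]
Thus $M=0$ or $M\ge(4(1+4K)q^2)^{-1}$. Since $\Phi\ge M^2$, this proves \eqref{eq:gap}.
\end{proof}

\section{Asymptotic parameters}
We now fix $\ell$ and let $m\to\infty$.

\begin{theorem}\label{thm:main}
There are absolute constants $\ell_0$ and $\kappa_0>0$ such that the following holds for every prime power $\ell\ge\ell_0$ and $q=\ell^4$. For an unbounded sequence of lengths, with consecutive ratios at most $q^{16}$, there are nested $q$-ary linear codes $\cC_D$, $0\le D\le q-2$, constructible in polynomial time, with these properties.
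\begin{enumerate}
\item $\cC_D$ is an H-LRC code with availability $(4,2)$ and the parameters of Proposition~\ref{prop:param}(a). It is defined by RS constraints of length $q$, eight on each symbol.
\item For $D\ge17q/\ell$, its rate $R$ and relative distance $\delta$ satisfy
\[
R\ge\Big(\frac Dq-\frac{17}\ell\Big)^8,\qquad \delta\ge\Big(1-\frac Dq\Big)^8-\frac{16}{\ell^2}.
\]
\item For $D\le q/4$, it is locally testable with $q$ queries and soundness $\kappa_0q^{-4}$.
\item $\cC_D*\cC_{D'}\subset\cC_{D+D'}$ whenever $D+D'\le q-2$.
\end{enumerate}
\end{theorem}
\begin{proof}
The lengths $q^4|\Gamma_m|$ behave as stated by \eqref{eq:size}. The parity checks can be listed once $\Gamma_m$ has been enumerated from its generators. Parts 1 and 2 follow from Proposition~\ref{prop:param}, since $B\le17q/\ell$ and $\lambda=8/\ell^2$. Part 3 is Proposition~\ref{prop:test}, which applies when $\ell$ exceeds an absolute constant. Part 4 holds because degrees add on every line.
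\end{proof}

In particular, given any $k$, take $\ell\ge\max(\ell_0,100k)$ and $D=\lfloor q/(4k)\rfloor$. Then $\cC_D,\cC_{2D},\dots,\cC_{kD}$ are all asymptotically good and locally testable, and products of $j\le k$ words of $\cC_D$ lie in $\cC_{jD}$. We have not tried to optimize the constants. The field is very large, and the estimates for $R$ and $\delta$ are far from the Singleton-type bounds for H-LRC codes.

\section{Short probabilistically checkable proofs}
\begin{theorem}\label{thm:pcp}
There are a finite field $\ff$, a constant $\gamma>0$, and a deterministic polynomial-time algorithm that turns a 3-CNF formula with $s\ge2$ clauses into a system of $O(s\log s)$ constraints, each on $O(1)$ variables over $\ff$. If the formula is satisfiable, so is the system. Otherwise every assignment violates at least a fraction $\gamma$ of the constraints.
\end{theorem}

Checking a constant number of random constraints gives a PCP of $O(s\log s)$ bits with $O(1)$ queries. The proof follows the usual algebraic pattern \cite{BS,BKKMS}: route the instance, extend the witness, and certify that a product vanishes on a subset. The factor $\log s$ enters only in the routing, and we do not know how to remove it.

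We need two lemmas. The first applies to any ring $\cO$ of Section~\ref{sec:cover}.

\begin{lemma}\label{lem:divide}
Let $D\ge0$. If $\varphi\in\cO$ has degree at most $D$ and vanishes on the fiber $y=0$, then $\varphi=\sum_{c=1}^dy_c\varphi_c$ with $\deg\varphi_c\le D+dB$.
\end{lemma}
\begin{proof}
Use induction on $d$, the case $d=0$ being trivial. By Lemma~\ref{lem:deg}(a), reduction modulo $y_1$ does not raise the degree. So in $\cO_{\{1\}}$ we have $\varphi=\sum_{c>1}y_c\varphi_c$ with $\deg\varphi_c\le D+(d-1)B$. Lift these $\varphi_c$ to $\cO$ by Proposition~\ref{prop:extend}. Then $\varphi-\sum_{c>1}y_c\varphi_c$ equals $y_1\varphi_1$ for some $\varphi_1$, and it has degree at most $D+dB+1$. Finally, $\deg(y_1\varphi_1)=1+\deg\varphi_1$.
\end{proof}

The second lemma is due to Krivelevich and Nenadov; see \cite{Kri}. We include the argument because we need it to be algorithmic.

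\begin{lemma}\label{lem:minor}
Let $X$ be a graph on $n$ vertices in which every set $A$ with $|A|\le2n/3$ has at least $|A|/12$ neighbors outside $A$. For an absolute constant $c>0$, any graph $G$ of maximum degree at most $4$ with at most $cn/\log n$ vertices can be found as a minor of $X$ in polynomial time.
\end{lemma}
\begin{proof}
Maintain a partition of the vertices of $X$ into sets $A,W,U$, starting with $A=W=\emptyset$. The set $W$ is a disjoint union of connected branch sets of size $O(\log n)$, which represent an induced subgraph of $G$. The set $A$ has at most $|A|/24$ neighbors in $U$.

As long as $|A|\le2n/3$, expansion forces $|A|\le24|W|$, which is at most $n/6$ when $c$ is small. Each step below adds at most $n/2$ vertices to $A$. So the bound $|A|\le n/6$ persists, and $U$ is never empty.

Take a vertex of $G$ that is not yet represented. If the branch set of one of its neighbors has no neighbor in $U$, move that set to $A$. Otherwise choose a vertex of $U$ adjacent to each such branch set, or any one vertex of $U$ if there are no such sets. Grow balls in $X[U]$ around the chosen vertices. If some ball $Z$ with $|Z|\le n/2$ has at most $|Z|/24$ neighbors in $U\setminus Z$, move $Z$ to $A$.

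If no such ball occurs, every ball has more than $n/2$ vertices at radius $O(\log n)$. The chosen vertices then lie in a connected subset of $U$ of size $O(\log n)$, which becomes the new branch set. Each step shrinks $U$ or discards a branch set, so after at most $2n$ steps all of $G$ is represented.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pcp}]
Fix a prime power $\ell\ge\max(\ell_0,4000)$. Implied constants may now depend on $\ell$. The standard reductions \cite{GJS} turn the formula into a graph $G$ with $O(s)$ vertices and maximum degree at most $4$, which is 3-colorable if and only if the formula is satisfiable.

\emph{Routing.} Let $X$ be the graph on $\Gamma$ that joins $g$ to $bg$ for all $b\in H\cup H'$. By Lemma~\ref{lem:exp}, the sum of the averaging operators of $H$ and $H'$ is at most $1+\lambda$ on functions of mean zero. Applied to the indicator function of a set $A$, this shows that $A$ has at least $\frac12(1-\lambda)|A|(1-|A|/|\Gamma|)$ outside neighbors. So $X$ satisfies the hypothesis of Lemma~\ref{lem:minor}. By \eqref{eq:size} we can choose $m$ with $|\Gamma|=O(s\log s)$ and find $G$ as a minor of $X$.

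Let $\pi$ be a cubic polynomial with three distinct roots in $\ff$, and put $\pi_1(Z,Z')=(\pi(Z)-\pi(Z'))/(Z-Z')$. On pairs of roots, $\pi_1$ vanishes exactly when $Z\ne Z'$. Impose the following equations on a function $z:\Gamma\to\ff$:
\begin{itemize}
\item $\pi(z(g))=0$ for every $g$;
\item $z(g)=z(bg)$ for every edge inside a branch set;
\item $\pi_1(z(g),z(bg))=0$ for every edge between the branch sets of adjacent vertices of $G$.
\end{itemize}
They have a solution if and only if $G$ is 3-colorable.

Let $\Gamma_0=\ker\theta$, a normal subgroup of index $q^4$. For each coset representative $c$, put $f_c(g)=z(cg)$ for $g\in\Gamma_0$. For $b\in H\cup H'$ we have $bc=c'\beta$, with $c'$ a representative and $\beta\in\Gamma_0$, so $z(bcg)=f_{c'}(\beta g)$. The equations therefore take the form
\begin{equation}\label{eq:csp}
\sum_\mu a_{j,\mu}(g)\,\mu\big((f_c(\beta g))_{c,\beta}\big)=0\qquad\text{for all }g\in\Gamma_0\text{ and all }j.
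\end{equation}
Here $j,c,\beta$ range over sets of size $O(1)$, $\mu$ ranges over monomials of degree at most $3$, and the functions $a_{j,\mu}$ are known.

\emph{The constraints.} Let $\Omega'\subset\Omega$ be the right orbit $\by_1=\by_2=0$, and let $\cO'$ be the corresponding quotient of $\cO$, with variables $y_5,\dots,y_8$. The fiber of $\Omega'$ over $y=0$ is $\Gamma_0$. For $\beta\in\Gamma_0$, the map $(y,g)\mapsto(y,\beta g)$ permutes $\Omega'$ and commutes with the right actions. It also induces an automorphism of $\cO'$ that preserves the degree.

Extend each $a_{j,\mu}$ by zero to $V$, and then to an element $\hat a_{j,\mu}\in\cO'$ of degree at most $B$. By Remark~\ref{rem:alg} and \eqref{eq:size}, this takes polynomial time. The variables of our system are the entries of $O(1)$ tables $F_c,\,Q_{j,k}:\Omega\to\ff$, where $5\le k\le8$. There are two kinds of constraints.
\begin{enumerate}
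\item[(i)] Each table has degree at most $9B$ on each line.
\item[(ii)] For each $j$ and each $\omega=(y,g)\in\Omega'$,
\[
\sum_\mu\hat a_{j,\mu}(\omega)\,\mu\big((F_c(\beta\omega))_{c,\beta}\big)=\sum_{k=5}^8y_k\,Q_{j,k}(\omega).
\]
\end{enumerate}
In all there are $O(|\Omega|)=O(s\log s)$ constraints, each on $O(1)$ variables.

\emph{Completeness.} Extend a solution $(f_c)$ of \eqref{eq:csp} to elements of $\cO'$ of degree at most $B$. The left side of (ii) then comes from an element of $\cO'$ of degree at most $4B$ that vanishes on the whole fiber $y=0$. Lemma~\ref{lem:divide} supplies elements $Q_{j,k}\in\cO'$ of degree at most $8B$. By Proposition~\ref{prop:extend}, all these elements lift to $\cO$ with degree at most $9B$. Their values on $\Omega$ satisfy (ii), and they satisfy (i) by Lemma~\ref{lem:deg}(b).

\emph{Soundness.} Suppose that a fraction less than $\gamma$ of the constraints is violated. Since $9B\le q/4$, Theorem~\ref{thm:main} shows that each table is within $O(\gamma)$ of a word of $\cC_{9B}$. Replace the tables by these codewords. As $\Omega'$ has density $q^{-4}$ and each $\beta$ permutes it, (ii) now fails on a fraction $O(\gamma)$ of $\Omega'$.

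The difference of the two sides of (ii) lies in $\RS^2_{28B}$ on every 3-cell and every 4-cell of $\Omega'$. We have $28B\le q/8$, so by Proposition~\ref{prop:param}(d) this difference is either identically zero or nonzero on more than half of $\Omega'$. For a small enough constant $\gamma$ it is identically zero. Setting $y=0$ gives a solution of \eqref{eq:csp}, so the formula is satisfiable.
\end{proof}

\end{document}
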